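# Double translation varieties in simple abelian varieties

Claude

*Autonomous unpublished manuscript*

By the theorem of Lie and Wirtinger, a nondevelopable hypersurface in $\mathbb C^g$ that is a sum of $g-1$ curves in two sufficiently general ways is parametrized by abelian integrals (see [L1]). The model is the theta divisor $W_{g-1}=\kappa-W_{g-1}$ of a Jacobian. If summands of higher dimension are admitted, there is a second example: a general point of the theta divisor of a cubic threefold is a difference of two points of the Fano surface in six ways [CG]. This note solves the problem of double translation in simple complex abelian varieties, for summands of any dimension and sums of any codimension. There are no further examples.

Let $A$ be a complex abelian variety of dimension $g=n+1$. Subvarieties are closed, irreducible and different from $A$. A *decomposition* of a subvariety $Z$ is an equality
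$$Z=X_1+\dots+X_s,\qquad \dim X_i>0,\qquad \sum \dim X_i=\dim Z .$$
Call $Z$ *indecomposable* if this forces $s=1$. On small open subsets $\Omega\subset Z$ the sum map has holomorphic inverses $z=\sum x_i(z)$, and each of them gives a splitting $T_zZ=\bigoplus T_{x_i}X_i$. We call $Z$ a *double translation variety* if, on some $\Omega$, two different unordered splittings arise from decompositions into indecomposable summands. The two decompositions may coincide.

This property is invariant under isogenies. We call $(A,Z)$ *isogenous* to $(A',Z')$ if some isogeny $A'\to A$ maps $Z'$ onto a translate of $[e]Z$ for some integer $e\ge 1$. Recall that $Z$ is *geometrically nondegenerate* if its map to each quotient of $A$ is surjective or generically finite onto its image. For simple $A$ this is automatic.

**Theorem**: *a) A geometrically nondegenerate subvariety of codimension at least two is never a double translation variety.*

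*b) A subvariety $Z$ of a simple abelian variety $A$ is a double translation variety if and only if $(A,Z)$ is isogenous to one of the following:*

1. *the Jacobian of a non-hyperelliptic curve with its theta divisor,*
2. *the intermediate Jacobian of a smooth cubic threefold with its theta divisor.*

If two splittings agree, the corresponding maps $x_i(z)$ differ by constants. So, apart from these two exceptions, subvarieties of a simple abelian variety have **unique factorization**: the indecomposable summands are unique up to order and translation. Statements of Torelli type follow by comparing summands. For instance, let $A$ be simple and $2\dim X\le g-2$. Then $X+X=Y+Y$ implies that $Y$ is a translate of $X$. Likewise $X-X=Y-Y$ implies $X=X_1+X_2$ and $Y=X_1-X_2$ up to translation, where $X_1$ or $X_2$ may be a point.

<u>Remark</u>: Little [L2], [L3] extended the Lie–Wirtinger theorem to theta divisors with two curve summands, under general position hypotheses. Schreieder [S] proved that one curve summand of an irreducible theta divisor already characterizes Jacobians. Arbitrary summands of theta divisors are the subject of a conjecture of Pareschi and Popa; for this and the related generic vanishing conjecture see [CMPS], [K2], [K3], [Ch], [MP]. There a principal polarization is given. Here none is assumed, and the main point of b) is that double translation produces one.

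Part a) is proved by differential geometry in steps 1 and 2. Part b) uses the convolution of perverse sheaves [KW], Krämer's correspondence between weights and characteristic cycles [K1], [K2], and the Hodge cocharacter of [KLM]. The use of Chern–Mather classes to recognize sums comes from [K2] and [JKLM].

<u>Proof of the theorem</u>: We shrink $\Omega$ whenever necessary.

**1)** Let $Z=X+Y=X'+Y'$ be decompositions with local inverses $z=x+y=x'+y'$. Then $P=dx$ and $P'=dx'$ are projectors of $T\Omega$. We show for indecomposable $X$:
$$\boxed{\,PP'=P'P\ \Longrightarrow\ T_xX\subset T_{x'}X'\ \text{ or }\ T_xX\subset T_{y'}Y'\,}$$

For $i,j\in\{0,1\}$ put $T_{ij}=\{v: Pv=iv,\ P'v=jv\}$. These distributions are integrable. Let $D$ be the flat connection of $A$. Since $T_xX$ depends only on $x$, the derivative along $\ker P$ preserves $\operatorname{im}P$, and vice versa. The same holds for $P'$.

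Let $u,v$ be sections of two different $T_{ij}$. Then $D_vu$ lies in the same $T_{ij}$ as $u$. This is clear if both indices differ. If, say, only the first differs, then $[u,v]=D_uv-D_vu$ lies in the eigenbundle of $P'$ containing $u$ and $v$. The two terms are its components with respect to $P$, so they lie in this eigenbundle too.

Hence all sums of the $T_{ij}$ are integrable, and there are product coordinates $t_{ij}$. A mixed second derivative of $z$ lies in two different $T_{ij}$ and therefore vanishes. Thus $z=\sum z_{ij}(t_{ij})$ and $x=z_{11}+z_{10}+\text{const}$. The leaves of $T_{11}$ and $T_{10}$ are open in intersections of translates of $X$ with translates of $X'$ and $Y'$, so they are algebraic. If both had positive dimension, $X$ would be decomposable.

In particular, two splittings with indecomposable summands coincide as soon as their projectors commute.

**2)** Let $\mathbb P\cong\mathbb P^n$ be the space of lines in $H^0(A,\Omega^1)$. Let $\Lambda_Z\subset A\times\mathbb P$ be the conormal variety and $\gamma_Z:\Lambda_Z\to\mathbb P$ the Gauss map. Over a smooth point $z$, the kernel of $d\gamma_Z$ at $(z,\omega)$ is the kernel of the second fundamental form $II_\omega$.

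Suppose $Z$ is geometrically nondegenerate and $z$ is very general. Then $\gamma_Z$ is quasi-finite at every point $(z,\omega)$. Otherwise $\omega$ vanishes on a curve through $z$, hence on the abelian subvariety $A_1$ generated by the differences of its points. The map $Z\to A/A_1$ contracts this curve, so it is surjective, and it is submersive at $z$. Since $\omega$ comes from $A/A_1$ and vanishes on $T_zZ$, we get $\omega=0$, which is absurd.

So the general $II_\omega$ is nondegenerate. A divisor of $\Lambda_Z$ along which $II_\omega$ has corank $\ge2$ is contracted by $\gamma_Z$, and therefore does not dominate $Z$. If $\operatorname{codim}Z\geq 2$, it follows that all members of a general pencil $\langle II_\omega,II_{\omega'}\rangle$ at $z$ have corank $\le1$. Then $II_\omega^{-1}II_{\omega'}$ has one-dimensional eigenspaces, so its centralizer is commutative.

For a decomposition $z=x+y$ the mixed second derivatives vanish. Hence $P=dx$ is self-adjoint for all $II_\omega$ and belongs to this centralizer. So all projectors commute, and step 1 proves a).

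**3)** From now on $A$ is simple and $Z$ is a double translation variety. By a) it is a divisor, and $n\ge2$. We show:
$$\boxed{\,\text{there is no decomposition } Z=X+Y \text{ with } X\times Y\to Z\text{ birational}\,}$$

Otherwise $x$ is a rational map $Z\dashrightarrow A$. For any decomposition $Z=X'+Y'$ its pullback to $X'\times Y'$ has the form $f(x')+f'(y')$. So the restriction of $P=dx$ to $T_{x'}X'$ is independent of $y'$, and its image lies in all hyperplanes $T_{x'}X'+T_{y'}Y'$. As $\gamma_Z$ is generically finite, these fill an open subset of the space of hyperplanes containing $T_{x'}X'$. Hence $P$ preserves $T_{x'}X'$, and likewise $T_{y'}Y'$.

By step 1, every splitting of $Z$ with indecomposable summands is then composed of one for $X$ and one for $Y$. These are unique by a), a contradiction.

**4)** Fix two decompositions of $Z$ into indecomposables which give different splittings. Let $\mathcal X$ be the finite set of their partial sums and the negatives of these.

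The intersection complexes $\delta_X$, $X\in\mathcal X$, generate under convolution a Tannakian category with reductive group $G$ [KW]. One works modulo perverse sheaves of Euler characteristic zero, which for simple $A$ are the shifted local systems. After applying a suitable $[e]$, all $X\in\mathcal X$ have trivial stabilizer and $G$ is connected ([W2], [JKLM] 3.5). Let $\mathfrak g$ be the derived Lie algebra of $G$, and $W$ its Weyl group. Write $V_\lambda$ for the irreducible $\mathfrak g$-module of highest weight $\lambda$; it need not come from a sheaf. The module attached to $\delta_X$ is denoted $V_X=V_{\lambda_X}$.

Let $K$ be the function field of $\mathbb P$. A *branch* of a subvariety $X$ is a point $x\in A(\overline K)$ of the generic fibre of $\gamma_X$. Put $\operatorname{rk}x=\dim X$; this is the generic rank of $dx$. The branches of subvarieties are exactly the solutions of $\langle\omega,dx\rangle=0$. So modulo $A(\mathbb C)$ they form a $\mathbb Q$-vector space $\mathcal L$, on which the rank is subadditive.

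By [K1], [K2], microlocalization is a fibre functor graded by branches, and the dimensions of the graded pieces are the multiplicities in the characteristic cycle. Characters of $G$ are skyscraper sheaves [KW]. Hence there is a homomorphism $p$ from the weight lattice of $\mathfrak g$ to $\mathcal L$ such that, for every object $U$ and counting multiplicities,
$$\boxed{\,p(\text{weights of }U)=\text{branches of the characteristic cycle of }U\,}$$
We are free to replace $p$ by $p\circ w$ with $w\in W$.

For $X\in\mathcal X$, different branches of $X$ remain different in $\mathcal L$, because the stabilizer is trivial. So the weights $\mu$ of $V_X$ with $\operatorname{rk}p(\mu)=\dim X$ have multiplicity one and correspond bijectively to the branches of $X$. In particular, $\lambda_X=\lambda_Y$ holds if and only if $X$ and $Y$ are translates.

**5)** Identify $L\in\hat A$ with a unitary local system. Since $A$ is simple, the groups $H^i(A,\delta_X\otimes L)$, $i\neq0$, vanish for $L$ in the complement $\hat A^\circ$ of a finite set ([KW], [Sch]). For such $L$, the functor $H^0(A,-\otimes L)$ is a fibre functor.

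We use two facts on polarizable complex Hodge modules ([Sa], [PPS]). The graded de Rham complex commutes with external products and proper direct images. The groups $H^i(A,\operatorname{gr}_j\mathrm{DR}(U)\otimes L)$ are the Hodge components of $H^i(A,U\otimes L)$. We grade so that the first nonzero step of the Hodge filtration has the highest degree.

For a convolution product $Q$ of the $\delta_X$, the algebra $\operatorname{End}_G(V_Q)$ is a Hodge substructure of $\operatorname{End}(V_Q)$. So the Hodge grading normalizes the common commutant of these algebras in $\bigoplus\mathfrak{gl}(V_X)$, which is the sum of $\mathfrak g$ and the scalars. Hence, as in [KLM], the grading of each $V_X$ is given up to a shift by one element $h\in\mathfrak g$. It is integral on the roots, and we take it dominant.

Every representation $U$ of the adjoint group is a summand of a sum of products $Q*Q^\vee$. On these the grading is exactly $h$, so all morphisms between them preserve the Hodge filtration. The Fourier–Mukai transforms of the graded pieces of $\mathrm{DR}(U)$ are vector bundles on $\hat A^\circ$. They define a tensor functor
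$$U\mapsto \mathcal E(U)=\bigoplus_j\mathcal E_j(U)$$
to graded vector bundles. This is a principal bundle for the adjoint group, with a reduction to the centralizer of $h$.

A polynomial of degree $k\le n$ in the weights, invariant under the Weyl group of this centralizer, therefore has a characteristic class in $H^{2k}(\hat A^\circ,\mathbb Q)=H^{2k}(\hat A,\mathbb Q)$. We identify this group with $H_{2k}(A,\mathbb Q)$ by the Fourier transform.

**6)** Let $\xi$ be the hyperplane class of $\mathbb P$. For a branch $x$ of $X$ put
$$c_k(x)=\frac{1}{\deg\gamma_X}\,pr_{A*}\bigl(\xi^{n-k}\cap[\Lambda_X]\bigr)\in H_{2k}(A,\mathbb Q).$$
This class vanishes for $k>\operatorname{rk}x$ and is a positive multiple of $[X]$ for $k=\operatorname{rk}x$. Moreover $c_k(ex)=e^{2k}c_k(x)$. For every finite $W$-invariant sum of weights $\eta=\sum m_\mu[\mu]$ and every $k\le n$ we claim
$$\boxed{\,\Phi_k(\eta):=\sum m_\mu\exp(t\mu(h))\,\frac{\mu^k}{k!}=\pm\, t^k\sum m_\mu c_k(p(\mu))+O(t^{k+1})\,}$$
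with a sign independent of $\eta$.

First let $\eta$ be the character of a representation $U$ of the adjoint group. Then $\Phi_k(\eta)=\sum_j \exp(jt)\operatorname{ch}_k\mathcal E_j(U)$. Let $\mathcal M$ be the filtered $\mathcal D$-module of $U$. The module $\operatorname{gr}\mathcal M$ defines a coherent sheaf $\mathcal G$ on $A\times\mathbb P$, whose cycle is the projectivized characteristic cycle. For large $j$ we have $\operatorname{gr}_j\mathcal M=Rpr_{A*}\mathcal G(j)$.

By Riemann–Roch, the component of $\operatorname{ch}(\operatorname{gr}_j\mathcal M)$ in $H_{2k}(A)$ is for large $j$ a polynomial of degree $\le n-k$ in $j$. Its coefficient of $j^{n-k}/(n-k)!$ is $c=\sum m_\mu c_k(p(\mu))$. So its generating series in $y$ is $c(1-y)^{k-g}$ plus poles of lower order. Passing to the de Rham complex multiplies the series by $\pm y^{-g}(1-y)^g$. Putting $y=\exp(-t)$ gives the formula.

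For general $\eta$, some $\sum m_\mu[e\mu]$ is a virtual character of the adjoint group. This substitution changes $\Phi_k(t)$ into $e^k\Phi_k(et)$ and multiplies $c_k$ by $e^{2k}$, so the formula follows.

The same computation applies to the graded bundle $\mathcal E(\delta_X)$ and shows that its first Chern class vanishes. Its endomorphism bundle is associated to our principal bundle. Hence the Chern characters of its graded pieces are also given by the weights of $V_X$.

Define the *level* $\ell(\mu)=\mu(h-w_0h)$, where $w_0$ is the longest element of $W$. For dominant $\lambda$, it is the difference between the extreme eigenvalues of $h$ on $V_\lambda$. Let $\nu$ be the number of distinct eigenvalues. Then
$$\boxed{\,\operatorname{rk}p(\mu)\le\nu-1\le\ell(\lambda)\quad\text{for all weights }\mu\text{ of }V_\lambda\,}$$
Indeed, if $k$ is the largest rank that occurs, then $\Phi_k(V_\lambda)$ vanishes to order exactly $k$. A nonzero combination of $\nu$ exponentials vanishes to order less than $\nu$.

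The Hodge degrees of $V_X$ lie in an interval of length $\dim X$, so $\ell(\lambda_X)=\dim X$. Also $h$ is nonzero in each simple factor of $\mathfrak g$. Otherwise the simple perverse sheaf attached to this factor would be smooth outside a finite set, hence a skyscraper sheaf or a local system. Thus $\ell(\lambda)>0$ for all dominant $\lambda\ne0$.

**7)** Let $U$ be a simple Hodge module on a simple abelian variety, neither a local system nor a skyscraper sheaf. Let $\mathcal F$ be the first nonzero step of its Hodge filtration. It has the same support as $U$, and $H^i(\mathcal F\otimes L)$ is a summand of $H^i(U\otimes L)$. So this group vanishes for almost all $L$ if $i>0$, and for all $L$ if $i=g$. Thus $\mathcal F$ is $M$-regular.

Let $\mathsf{FM}$ be the Fourier–Mukai transform composed with Grothendieck duality, an involutive anti-equivalence. By [PP], $\mathsf{FM}(\mathcal F)$ is a torsion-free sheaf of rank $\chi(\mathcal F)$. Hence $\chi(\mathcal F)>0$, and for general $L$ the top Hodge component of $U$ is $H^0(\mathcal F\otimes L)$.

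Suppose $\chi(\mathcal F)=1$. Then $\mathsf{FM}(\mathcal F)=\mathcal I_T\otimes\mathcal N$ for a finite scheme $T$ and a line bundle $\mathcal N$. Transforming back gives an exact sequence
$$0\to\mathcal U\to\mathsf{FM}(\mathcal N)\to\mathcal F\to0,\tag{1}$$
where $\mathcal U=\mathsf{FM}(\mathcal O_T)$ is a homogeneous bundle of rank equal to the length of $T$. As $\mathcal F$ has support of positive dimension, $\mathcal N$ is not numerically trivial. It is therefore nondegenerate. Since $\mathsf{FM}(\mathcal N)$ is a sheaf, $\mathcal N$ is ample.

Call a node $c$ of the Dynkin diagram *marked* if $\ell(\alpha_c)>0$. For its fundamental weight we obtain
$$\boxed{\,\ell(\omega_c)\ge n,\ \text{ and in case of equality }\operatorname{rk}p(w\omega_c)=n\text{ for some }w\in W\,}$$
After dualizing we may assume $\alpha_c(h)>0$. The top eigenspace of $h$ in $V_{e\omega_c}$ is then a line. Choose $e$ such that this is a representation of the adjoint group. By the above, the characteristic class of $-\omega_c$ is ample, so $\Phi_n(V_{\omega_c})\ne0$. As it vanishes to order at least $n$, we get $\ell(\omega_c)\ge n$.

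In case of equality the order is exactly $n$, so some weight has rank $n$. Its dominant conjugate has level $n$ by step 6, and $\omega_c$ is the only weight of $V_{\omega_c}$ of that level.

**8)** Let $X\in\mathcal X$, and suppose $V_X\subset V_{\lambda'}\otimes V_{\lambda''}$ with $\lambda',\lambda''\ne0$ and $\ell(\lambda')+\ell(\lambda'')=\dim X$. Then a branch of $X$ is a sum of two branches of ranks at most $\ell(\lambda')$ and $\ell(\lambda'')$. Both bounds must be attained, so $X$ is decomposable. In particular, an indecomposable summand of $Z$ has a fundamental highest weight. Its node is unmarked, since its level is less than $n$.

Let $\mathfrak l$ be the Levi subalgebra of the unmarked nodes. The part $V_X^+\subset V_X$ of highest level is the irreducible $\mathfrak l$-module of highest weight $\lambda_X$. Consider a decomposition $Y=X_1+\dots+X_s$ with $X_i\in\mathcal X$ and with sum map $\pi$.

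A constituent of $\delta_{X_1}*\dots*\delta_{X_s}$ with support $Y$ has level $\dim Y$, by step 6. Conversely, a constituent of this level meets the top Hodge component. That component comes from the direct image of the canonical sheaf of a resolution of $\prod X_i$, which is torsion-free on $Y$ and has no higher direct images. So the constituent has support $Y$. This gives a bijection
$$\boxed{\,\text{simple summands of the local system }\pi_*\mathbb C\ \longleftrightarrow\ \text{simple summands of }V_{X_1}^+\otimes\dots\otimes V_{X_s}^+\,}$$
In particular, $\pi$ is birational if the tensor product is irreducible.

If all $X_i$ equal $X$, we take invariants under the symmetric group $\Sigma_s$, as is done for curves in [W1]. The local system of $X^s/\Sigma_s\to Y$ then corresponds to $\operatorname{Sym}^sV_X^+$ for even $\dim X$, and to $\Lambda^sV_X^+$ for odd $\dim X$.

**9)** Let $Z=X_1+\dots+X_s$ be one of our two decompositions. The nodes of the $X_i$ all lie in one connected component $M$ of the unmarked diagram. Otherwise, grouping the summands would give $Z=X+Y$ with $V_X^+\otimes V_Y^+$ irreducible, contrary to step 3.

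For $j\in M$ put $\kappa_j=\sum_{c\notin M}|\langle\alpha_j,\alpha_c^\vee\rangle|\,\omega_c$. Only marked nodes occur in this sum. By step 6 some $\kappa_j$ is nonzero, and by step 7 each nonzero $\kappa_j$ has level at least $n$. Write $\varpi_i=\sum_j\beta_{ij}\alpha_j$ for the fundamental weights of $M$, numbered as in [B]. Then $\omega_i=\sum_j\beta_{ij}(\alpha_j+\kappa_j)$, hence
$$\ell(\omega_i)=\sum_{j\in M}\beta_{ij}\,\ell(\kappa_j).\tag{2}$$
We say that $M$ is *attached only at $j$* if $\kappa_j$ is a fundamental weight $\omega_c$ of level $n$ and all other $\kappa_i$ vanish. Our aim in this step is the following statement.

$(*)$ *For one of the two decompositions, $M$ is attached only at one node $j$, and $Z=X+Y$ with $X,Y\in\mathcal X$, where $\lambda_X,\lambda_Y$ are fundamental weights with nodes in $M$ and $V_X^+,V_Y^+$ are dual under $[\mathfrak l,\mathfrak l]$. Either $M$ has type $A$ and the two nodes are its ends, or $\dim X=\dim Y$ and $(M,V_X^+,j)$ is one of*
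$$(B_r,\text{spin},1),\qquad (C_r,\text{standard},r),\qquad (D_r,\text{standard},r).$$

We need the following claim, in which $D_3=A_3$ with middle node $1$. It is proved in step 10.

*Claim. Suppose $M=D_r$, $r\ge3$, is attached only at $1$. If $r\ge4$, no half-spin node belongs to an indecomposable member of $\mathcal X$. If $r=3$, at most one does.*

Suppose first that $M$ is not of type $A$. The tables in [B] show $\beta_{ij}\ge\frac12$. Up to diagram automorphisms, equality holds only for $(i,j)=(r,1)$ in types $B_r,D_r$, and for $(i,j)=(1,r)$ in types $C_r,D_r$. By (2) all summands have dimension at least $n/2$. So $s=2$, equality holds, and $M$ is attached only at $j$. The claim excludes $D_r$ with $j=1$, which includes all cases for $D_4$. In the remaining cases $j$ determines $i$, and the module is self-dual. This gives $(*)$.

Now let $M=A_{m-1}$, so that $\beta_{ij}=\beta_{ji}=i(m-j)/m$ for $i\le j$. Let $i$ be the node of a summand. If $\kappa_j,\kappa_{j'}\ne0$ with $j<i<j'$, then (2) gives $\ell(\omega_i)\ge n$, which is impossible. So, after possibly reversing the numbering, $\kappa_1=\dots=\kappa_{i-1}=0$. If $i>1$, then
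$$\omega_i=\omega_1+\omega_{i-1}-(\alpha_1+\dots+\alpha_{i-1}).$$
Hence $V_{\omega_i}\subset V_{\omega_1}\otimes V_{\omega_{i-1}}$ with additive levels, contrary to step 8. So each node is an end of $M$. Moreover, by (2),
$$\ell(\omega_1)+\ell(\omega_{m-1})=\sum_j\ell(\kappa_j)\ge n.\tag{3}$$
If both ends occur, or if $m=2$, this forces $s=2$ and gives $(*)$.

Otherwise $m\ge3$, and all $X_i$ are translates of one $X$, say with node $1$. By step 8 the map $X^s/\Sigma_s\to Z$ is birational. The weight $\lambda_Z$ restricts to $s\varpi_1$ or $\varpi_s$ on $M$, where $\varpi_m=0$, and it vanishes on the other unmarked nodes. If it also vanishes on $M$, then $s=m$, and (2) gives $n=\sum(m-j)\ell(\kappa_j)$. So $M$ is attached only at $m-1$, and $(*)$ holds for $X_1$ and $Y=X_2+\dots+X_s$.

It remains to exclude that both decompositions have this last form, with $\lambda_Z$ nonzero on $M$. Then $\lambda_Z$ determines $M$, so it is the same for both. Let the second decomposition consist of $s'$ translates of $X'$. If $X$ and $X'$ have the same node, they are translates, and the two splittings agree by birationality.

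So they have opposite nodes, and (3) gives $n/s+n/s'\ge n$. Thus $s=s'=2$, and $M$ is attached only at one node. Comparing the two expressions for $\lambda_Z$ gives $m=4$. Since $\dim X=\dim X'$, the attached node is the middle one. This contradicts the claim for $r=3$.

**10)** <u>Proof of the claim</u>: The connected Dynkin diagram containing $M$ has a branch node adjacent to two ends. So it is $D_{q+r}$, and $c$ is its node $q$. In the usual coordinates $\omega_c=e_1+\dots+e_q$, and
$$\ell(e_1)\ge\dots\ge\ell(e_q)>0=\ell(e_{q+1})=\dots=\ell(e_{q+r}).$$
The fundamental weights preceding $\omega_c$ have level less than $n$, so $c$ is the only marked node of this diagram. Hence $h$ has three eigenvalues on the vector representation, and $\operatorname{rk}p(e_j)\le2$ by step 6.

By step 7 we may assume that $z'=p(\omega_c)$ is a branch of a divisor $Z'$. For $\varepsilon\in\{\pm1\}^r$ put
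$$x_\varepsilon=\tfrac12\Bigl(z'+\sum_{j=1}^r\varepsilon_j\,p(e_{q+j})\Bigr).$$
This is the image of a half-spin weight, so its rank is at most $n/2$. As $x_\varepsilon+x_{-\varepsilon}=z'$, the rank equals $n/2$, and we have a decomposition of $Z'$. Its projector on $T=T_{z'}Z'$ is
$$P_\varepsilon=\tfrac12\Bigl(1+\sum\varepsilon_jE_j\Bigr),\qquad E_j=dp(e_{q+j})\circ(dz')^{-1}.$$
Each $E_j$ is a difference of two such projectors. So it has trace zero and is self-adjoint for the second fundamental form. Its rank is at most two. The equations $P_\varepsilon^2=P_\varepsilon$ say that the $E_j$ anticommute and that $\sum E_j^2=1$.

Some $E_j$, say $E_1$, is therefore not nilpotent. It has two nonzero eigenvalues, which are opposite, and $T=T'\oplus\ker E_1$ with $T'=\operatorname{im}E_1$ of dimension two. All $E_j$ preserve this orthogonal sum. On $T'$, the self-adjoint operators anticommuting with $E_1$ are the multiples of one invertible operator. So the set $J=\{j:E_j|_{T'}\ne0\}$ has at most two elements. For $j\in J$ the operator $E_j$ is invertible on $T'$, and hence vanishes on $\ker E_1$.

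Changing the signs $\varepsilon_j$, $j\in J$, replaces $P_\varepsilon$ by $1-P_\varepsilon$ on $T'$, where it has rank one, and leaves it unchanged on $\ker E_1$. The two projectors commute. If $n>2$, step 1 shows that every $x_\varepsilon$ is a branch of a decomposable variety. But a member of $\mathcal X$ with a half-spin node has some $x_\varepsilon$ as a branch. This proves the claim for $n>2$.

If $n=2$, then $T=T'$, so at least $r-2$ of the $p(e_{q+j})$ vanish. For $r\ge4$, changing two of the corresponding signs gives two weights of one half-spin module with the same image of rank $n/2$, contrary to step 4. For $r=3$, changing one sign shows that varieties belonging to the two half-spin nodes would be translates of each other. This also contradicts step 4.

**11)** Now assume $(*)$. We show
$$\boxed{\,Z\text{ is the image of a theta divisor under an isogeny}\,}$$
Replacing $Z$ by $-Z$ if necessary, we have $\alpha_c(h)>0$. Then $V_X^+$ and $V_Y^+$ are the top eigenspaces of $h$. Their tensor product contains exactly one submodule of dimension one. By step 8 it belongs to a constituent $U$ of $\delta_X*\delta_Y$ with support $Z$, and the highest weight of $U$ is $\omega_c$.

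So (1) applies to $U$. As $\mathcal F$ is a torsion sheaf, $\mathcal U$ and $\mathsf{FM}(\mathcal N)$ have the same positive rank. Twists of $\mathsf{FM}(\mathcal N)$ by homogeneous bundles $\mathcal V$ have no higher cohomology, hence
$$H^n(\mathcal F\otimes\mathcal V)=H^g(\mathcal U\otimes\mathcal V).\tag{4}$$
In particular $H^n(A,U\otimes L)\ne0$ for some $L$. This is intersection cohomology of top degree, so $U\otimes L\cong\delta_Z$. Therefore $\chi(\omega_{\tilde Z})=1$ for a resolution $\tilde Z$ of $Z$. The top component of $V_Z$ is thus a line, and $U=\delta_Z$.

The rest is the usual cohomological recognition of theta divisors (compare [BLNP]). Factor $\tilde Z\to A$ into a map $f:\tilde Z\to A'$ and an isogeny $A'\to A$, such that $f^*$ is injective on $\operatorname{Pic}^0$. Apply (1) on $A'$ to $\mathcal F=f_*\omega_{\tilde Z}$. By (4), $T$ is supported at the origin, so $\mathcal U$ is unipotent. Since $f^*$ is injective on $H^1(\mathcal O)$, induction on the rank gives $h^0(f^*\mathcal U)=h^0(\mathcal U)$. Now (4) with $\mathcal V=\mathcal U^\vee$ and Serre duality give
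$$\operatorname{length}T=\dim\operatorname{End}\mathcal U=h^0(f^*\mathcal U)=h^0(\mathcal U)=\dim\operatorname{Hom}(\mathcal O_T,\mathcal O_{0})=1.$$
So $\mathsf{FM}(\mathcal N)$ is an ample line bundle with $\chi=1$, and $\Theta=f(\tilde Z)$ is its divisor.

**12)** Put $a=\dim X$ and $b=\dim Y$, with $a\le b$. Let $\rho=\dim V_X^+$, and let $\pi:X\times Y\to Z$ be the sum map. We compute $\deg\pi$ in two ways.

We may assume that $z=p(\omega_c)$ is a branch of $Z$. Each weight $\mu$ of $V_X^+$ gives a point $(p(\mu),p(\omega_c-\mu))$ of the fibre of $\pi$ over $z$. By step 4 these are $\rho$ different points. The Galois group of $\overline K/K(z)$ is transitive on this fibre.

For $\sigma$ in this group, $\sigma\circ p$ and $p$ agree on all characters of $\mathfrak g$-modules. As characters separate the $W$-orbits in a maximal torus, we have $\sigma\circ p=p\circ w$ for some $w\in W$. By step 4, $w$ fixes $\omega_c$. It therefore preserves the set of weights $\mu$ of $V_X$ for which $\omega_c-\mu$ is a weight of $V_Y$, and these are the weights of $V_X^+$. Hence $\deg\pi=\rho$.

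Next let $\theta$ be the characteristic class of $\omega_c$. By step 11, $-\theta$ is the pullback of the principal polarization of $\hat A'$. Let $\sum f_j$ be the Chern character of the top component of $\mathcal E(\delta_X)$. This component is the transform of a sheaf of generic rank one on $X$. So $f_0=\rho$, $f_a=\pm[X]$, and $f_j=0$ for $a<j\le n$. The same reasoning applies to $Y$ and $Z$. Thus $\theta^n/n!=\pm[Z]$, and by the duality in $(*)$
$$\sum_{j=0}^a(-1)^jf_j\,\frac{\theta^{k-j}}{(k-j)!}=\begin{cases}\pm[Y],&k=b,\\ 0,&b<k\le n.\end{cases}$$

Take the Lefschetz decomposition with respect to $\theta$. For $d\ge1$, the primitive parts of degree $2d$ of $f_d,\dots,f_a$ satisfy the $a+1-d$ equations with $b<k\le g-d$. The matrix $(1/(k-j)!)$ of this system reduces to a Vandermonde matrix, so these parts vanish. For $d=0$ the equations define the Padé approximant of the exponential function with denominator of degree $a$ and numerator of degree $b$. Its leading coefficients give
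$$\pm[X]=\frac{\rho}{\binom na}\,\frac{\theta^a}{a!},\qquad \pm[Y]=\frac{\rho}{\binom na}\,\frac{\theta^b}{b!}.$$
The Fourier transform takes the Pontryagin product to the cup product. So $[X]*[Y]=\deg\pi\cdot[Z]$ gives $\deg\pi=\rho^2/\binom na$. Together,
$$\boxed{\,\rho=\binom na\,}$$
Lift $X$ and $Y$ to summands of $\Theta\subset A'$. The lifts have trivial stabilizers, as $\Theta$ does, so they map birationally onto $X$ and $Y$. By the last two displays they have minimal cohomology classes.

<u>Conclusion</u>: Suppose $a\ge2$, and go through the cases of $(*)$.

- For $M=A_{m-1}$ we have $m=\binom na$. By (2), the numbers $j$ and $m-j$ are $ma/n$ and $mb/n$ in some order, so both are at least $3$. Thus $j$ is a branch node with two arms of length at least two. The ambient diagram has type $E$, so $m\le8$, which forces $a=b=2$.
- For $M=B_r$ we would have $2^r=\binom{2a}a$, which is impossible.
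- For $M=C_r$ or $D_r$, attached at the node $r$, the classification of Dynkin diagrams gives $r\le7$. So $\binom{2a}a=2r\le14$, and again $a=b=2$.

Hence either $\Theta$ has a curve summand, or $g=5$ and $\Theta$ is a sum of two surfaces of minimal class. In the first case $(A',\Theta)$ is a Jacobian, by [S]. In the second it is a Jacobian or the intermediate Jacobian of a smooth cubic threefold, by [CMPS].

It remains to decide which of these theta divisors are double translation varieties. On the Jacobian of a curve $C$, every summand of $\Theta$ is a translate of some $\pm W_d$ [K3]. If $C$ is hyperelliptic, then $-C$ is a translate of $C$. Since $C^{g-1}/\Sigma_{g-1}\to\Theta$ is birational, the splitting is unique. If $C$ is not hyperelliptic, the two halves of a general canonical divisor give different splittings, because the canonical map is an embedding.

For a cubic threefold with Fano surface $F$, the difference map $F\times F\to\Theta$ has degree six, and the projectivized tangent plane of $F$ at a line is that line [CG]. So there are different splittings. Finally, $F$ is indecomposable. Otherwise each tangent direction of a curve summand would be a point of the cubic lying on infinitely many lines. There are only finitely many such points [CG], so the curve would be elliptic, which is impossible in a simple abelian variety. This proves b).

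<u>Remark</u>: Simplicity of $A$ is essential to our proof of b), since it makes $\hat A\setminus\hat A^\circ$ finite. The argument does not classify double translation divisors in non-simple abelian varieties, nor germs of analytic hypersurfaces in $\mathbb C^g$.
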